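\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kf}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\R}{\mathbb R}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title[Shrinking Ricci solitons with symmetry]{Shrinking Ricci Solitons with Symmetry:\\ Non-existence and Non-K\"ahler Examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

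\begin{abstract}
We extend the non-existence theorem of B\"ohm and Dancer--Hall--Wang to complete shrinking Ricci solitons of any cohomogeneity, with no assumption on the singular orbits. For principal orbits with two summands the resulting criterion is necessary and sufficient. We also construct, for all large $m$, non-Einstein, non-K\"ahler, irreducible shrinking solitons of cohomogeneity one on $\HP^{m+1}$ and on the complement of a point in $\HP^{m+1}$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{\bf Introduction}

By a \emph{shrinker} we mean a complete connected Riemannian manifold $(M,g)$ with a function $u$ such that
\begin{equation}\label{GRS}
\ric(g)+\hess(u)=\lambda g,\qquad \lambda>0.
\end{equation}
Shrinkers model singularities of the Ricci flow. We include among them the Einstein manifolds of positive scalar curvature.

For a long time the only known irreducible non-Einstein examples were K\"ahler. Among them are the compact solitons of Koiso \cite{Koi} and Cao \cite{Ca}, the noncompact ones of Feldman, Ilmanen and Knopf \cite{FIK}, and the generalisations in \cite{DW}. Very recently Buttsworth and Wood \cite{BW} gave a computer-assisted construction of a non-K\"ahler example on a compact $8$-manifold. In the other direction, Deng and Wang \cite{DeW} proved that cohomogeneity one shrinkers on $S^4$ and $S^2\times S^2$ are standard.

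A general obstruction was found by Dancer, Hall and Wang \cite[\S3]{DHW}, following B\"ohm's work on Einstein metrics \cite{B}. They showed that a \emph{closed} $G$-manifold of \emph{cohomogeneity one}, with principal orbit $G/K$ and two singular orbits, carries no invariant soliton if the isotropy representation has an isotypic summand $\m$ such that:

\smallskip
(i) the traceless Ricci tensor of every invariant metric on $G/K$ is negative definite on $\m$;

(ii) $\m$ is irreducible;

(iii) $\m$ does not collapse at either singular orbit.
\smallskip

\noindent For Einstein metrics on double disc bundles with two summands, Chi \cite{Chi} has since excluded some further cases by a different method.

In \S1 we derive a differential inequality for the orbit metrics of an arbitrary compact group action. In \S2 we use it to prove that (i) alone is an obstruction, provided $[\kf,\m]\ne0$ (Theorem \ref{nonexistence}). Conditions (ii) and (iii), compactness and cohomogeneity one are all removed, and no curvature bound is assumed. The proviso cannot be dropped. As a consequence, a space $G/K$ with two inequivalent summands, neither centralised by $\kf$, is the principal orbit of a shrinker if and only if it has an invariant Einstein metric.

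The numerical searches in \cite[\S5]{DHW} found no new solitons with two summands. One might therefore hope for a stronger non-existence theorem, saying that every cohomogeneity one shrinker with two summands is Einstein, K\"ahler or locally a product. In \S\S3--4 we show that this is false, in both the compact and the noncompact case. For all large $m$ there are irreducible, non-Einstein, non-K\"ahler shrinkers on $\HP^{m+1}$ and on $\HP^{m+1}\setminus\{\mathrm{pt}\}$ (Theorem \ref{existence}). Steady and expanding solitons on the latter space were constructed by Wink \cite{Wi} and Chi \cite{Chi2}. To our knowledge, our examples give the first infinite family of compact irreducible shrinkers that are neither Einstein nor K\"ahler, and the first noncompact irreducible non-K\"ahler shrinkers. The proof uses no computer, but it does not give an explicit bound on $m$.

\section{\bf The soliton equation along the orbits}

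Let a compact Lie group $G$ act isometrically on a shrinker, with principal isotropy group $K$. After averaging, $u$ is invariant. Fix an $\mathrm{Ad}_G$-invariant inner product $Q$ on $\g$, and put $\p=\kf^\perp$ and $n=\dim\p$. We identify elements of $\g$ with Killing fields and define a symmetric endomorphism $P_x$ of $\g$ by
\[
Q(P_xX,Y)=g_x(X,Y).
\]
Its kernel is the isotropy algebra $\g_x$.

Let $N$ be the closure of $\{x: G_x=K\}$. It meets every orbit. For $x\in N$ the map $P_x$ commutes with $\mathrm{Ad}_K$, so it preserves $\p$ and each isotypic summand of $\p$. We write $T_x^\perp$ for the normal space of the orbit through $x$. The \emph{slice} at $x$ is the image under $\exp$ of a small ball in $T_x^\perp$. For the slice theorem and Kleiner's lemma we refer to \cite[Ch.~3]{AB}.

\begin{lem}\label{slice}
If $x\in N$ and $H=G_x$, then $K$ is a principal isotropy group of $H$ on $T_x^\perp$. If moreover $\dim H=\dim K$, then $K$ acts trivially on $T_x^\perp$ and the slice lies in $N$.
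\end{lem}

\begin{proof}
Choose $x_j\to x$ with $G_{x_j}=K$, and write $x_j=g_j\exp v_j$ with $g_j\to e$ and $v_j\in T_x^\perp$ small. The groups $g_j^{-1}Kg_j=H_{v_j}$ are principal for $H$, so they equal $h_jK'h_j^{-1}$ for a fixed $K'$ and some $h_j\in H$. Passing to a subsequence gives $K=hK'h^{-1}$ with $h\in H$. If $\dim H=\dim K$, then $H$ acts through a finite group. The principal isotropy group is then the kernel of the action, and it is the isotropy group of a dense set of vectors.
\end{proof}

Let $O$ be the orbit through $x$, let $e_a$ be an orthonormal basis of $T_x^\perp$, and let $L_a=(\nabla e_a)^\top$ be the shape operators of $O$. Put $\Delta_u=\Delta-\nabla_{\nabla u}$. At $x$ we define
\[
\D\psi=\Delta_u\psi-\Delta^O(\psi|_O)=\sum_a\hess\psi(e_a,e_a)+d\psi\Big(\sum_a(\tr L_a)e_a-\nabla u\Big).
\]
This depends only on the restriction of $\psi$ to the slice, and $\D\psi\le0$ if that restriction has a maximum at $x$.

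For $X\in\g$ we have $\Delta X=-\ric(X)$ and $\nabla_{\nabla u}X=\nabla_X\nabla u$, so $\Delta_uX=-\lambda X$. Hence
\begin{align*}
\Delta_u\langle X,Y\rangle&=2\langle\nabla X,\nabla Y\rangle-2\lambda\langle X,Y\rangle,\\
\Delta^O\langle X,Y\rangle&=2\langle\nabla^OX,\nabla^OY\rangle-2\ric^O(X,Y).
\end{align*}
The skew endomorphism $\nabla X$ has tangential block $\nabla^OX$, mixed blocks given by the vectors $L_aX$, and a normal block which we call $AX$. Subtracting, we obtain
\begin{equation}\label{Dg}
\begin{split}
\D\langle X,Y\rangle&=2\ric^O(X,Y)-2\lambda\langle X,Y\rangle+4\sum_a\langle L_aX,L_aY\rangle+2\langle AX,AY\rangle,\\
e_a\langle X,Y\rangle&=2\langle L_aX,Y\rangle.
\end{split}
\end{equation}

Now let $\m$ be an isotypic summand of $\p$ with $[\kf,\m]\neq0$. The vectors of $\m$ centralised by $\kf$ form a $K$-submodule, which must be zero. Thus $[\kf,\m]=\m$. Suppose that
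\begin{equation}\label{nocollapse}
\m\cap\g_x=0\quad\text{for all }x\in N.
\end{equation}
For $c>0$ consider
\[
F_c(x)=\big(\det P_x|_\p\big)^c\,\big\|(P_x|_\m)^{-1}\big\|,
\]
where the norm is the operator norm. This function is continuous on $N$ and is positive exactly where $\dim G_x=\dim K$. When $\m$ is irreducible and $c=1/n$, it is a constant multiple of a negative power of the function used in \cite{B,DHW}.

\begin{prop}\label{barrier}
Let $x\in N$ with $F_c(x)>0$, and let $S$ be the scalar curvature of the orbit through $x$. There are $X\in\m$ with $|X|_x=1$ and a smooth function $y\le\log F_c$ on the slice, with equality at $x$, such that
\[
\tfrac12\,\D y\ \ge\ c\,(S-n\lambda)-\big(\ric^O(X,X)-\lambda\big).
\]
\end{prop}

\begin{proof}
Choose a $Q$-orthogonal, $g_x$-orthonormal basis $X_1,\dots,X_n$ of $\p$ consisting of eigenvectors of $P_x$, where $X=X_1\in\m$ belongs to the least eigenvalue of $P_x|_\m$. Let $\Gamma_{ij}=\langle X_i,X_j\rangle$. On the slice, which lies in $N$, we have
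\[
(\Gamma^{-1})_{11}=\frac{Q(P^{-1}X,X)}{Q(X,X)^2}\le\frac{\|(P|_\m)^{-1}\|}{Q(X,X)},
\]
with equality at $x$. So we may take $y=c\log\det\Gamma+\log(\Gamma^{-1})_{11}+\text{const}$.

The map $A$ is $K$-equivariant and $K$ acts trivially on $T_x^\perp$, so $A$ vanishes on $[\kf,\m]=\m$. Since $\Gamma(x)$ is the identity, (\ref{Dg}) gives
\begin{align*}
\D\log\det\Gamma&=\tr\D\Gamma-\sum_a\tr(e_a\Gamma)^2=2(S-n\lambda)+2\sum_i|AX_i|^2,\\
\D\log(\Gamma^{-1})_{11}&=-\D\Gamma_{11}+\sum_a\Big(2\big((e_a\Gamma)^2\big)_{11}-(e_a\Gamma_{11})^2\Big)\\
&=2\lambda-2\ric^O(X,X)+4\sum_a\big(|L_aX|^2-\langle L_aX,X\rangle^2\big).
\end{align*}
The final sum in each formula is nonnegative.
\end{proof}

\section{\bf Non-existence results}

Two difficulties have to be overcome before Proposition \ref{barrier} can be used. We must establish (\ref{nocollapse}), and we must find a maximum of $F_{1/n}$ when $M$ is noncompact. For the first we apply the proposition to a sphere in a slice representation. For the second we keep the Hessian term that is usually discarded in the weighted Laplacian comparison theorem \cite{WW}.

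\begin{thm}\label{nonexistence}
Let $K$ be a closed subgroup of a compact Lie group $G$, and let $\m$ be an isotypic summand of $\p$ with $[\kf,\m]\ne0$. Suppose that the traceless Ricci tensor of every invariant metric on $G/K$ is negative definite on $\m$. Then $G/K$ is not the principal orbit of any isometric $G$-action on a shrinker, compact or not.
\end{thm}

\begin{proof}
Suppose that such an action exists.

\emph{Step 1: condition (\ref{nocollapse}) holds.} If not, choose $x\in N$ with $\m\cap\g_x\neq0$ and with $H=G_x$ minimal subject to this. Let $\Sigma$ be the unit sphere in the orthogonal complement of the $H$-fixed vectors in $T_x^\perp$. By Lemma \ref{slice}, $H/K$ is a principal orbit in $\Sigma$. Its dimension $n'$ is at least $2$, because $\kf$ acts nontrivially on $\m\cap\h$. So $\Sigma$ is Einstein with constant $\lambda'>0$.

If $v\in\Sigma$ is a limit of vectors with isotropy group $K$, then $\exp(sv)\in N$ for small $s>0$, and this point has isotropy group $H_v\subsetneq H$. By minimality, (\ref{nocollapse}) holds for the action of $H$ on $\Sigma$ and the isotypic summand $\m\cap\h$ of $\p\cap\h$. Apply Proposition \ref{barrier} to this action, with $c=1/n$, at a maximum of $F_c$. We obtain an invariant metric $\gamma$ on $H/K$ and a unit vector $X\in\m\cap\h$ with
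\[
\ric_\gamma(X,X)-\frac{S_\gamma}{n}\ \ge\ \lambda'\Big(1-\frac{n'}{n}\Big).
\]
If $n'=n$, then $\gamma$ defines an invariant metric on $G/K$, and this contradicts the hypothesis. If $n'<n$, give $G/K$ the metric $s\gamma\oplus Q|_{\h^\perp}$. By the formulas for the canonical variation \cite[9.70, 9.80]{Be}, its traceless Ricci curvature in the direction of $X$ is
\[
s^{-1}\big(\ric_\gamma(X,X)-S_\gamma/n\big)+O(1)\qquad\text{as }s\to0.
\]
This is positive for small $s$, again a contradiction.

Put $F=F_{1/n}$. At every point where $F>0$, Proposition \ref{barrier} now gives a lower barrier $y$ for $\log F$ with $\D y>0$. Hence $F$ has no maximum on $N$, and so $M$ is noncompact.

\emph{Step 2: localisation.} Let $r$ be the distance from a fixed principal orbit. Choose $t_0>0$ below the normal injectivity radius of this orbit, and let $C_0=\max_{r=t_0}|\Delta_ur|$. For large $R$ let $x_R$ maximise $(R-r)^6F$ on the compact set $N\cap\{r\le R\}$, and put $l=r(x_R)<R$. It suffices to bound $l$ independently of $R$, since a limit point of the $x_R$ is then a maximum of $F$. We may assume that $l>t_0+1$.

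Let $\gamma:[0,l]\to M$ be a shortest geodesic from $\{r=0\}$ to $x_R$. It is normal to the orbits, so $K$ fixes it by Lemma \ref{slice}. By Kleiner's lemma the isotropy groups of its interior points are contained in $G_{\gamma(0)}$, and hence equal $K$. Thus $\gamma$ lies in $N$.

For $0<t<l$ the function $r$ is smooth near $\gamma(t)$, and $\xi(t)=\Delta_ur(\gamma(t))$ satisfies the Riccati equation
\begin{equation}\label{riccati}
\dot\xi=-\lambda-|\hess r|^2.
\end{equation}
The restriction of $\hess r$ to the orbit is the shape operator in the direction $\dot\gamma$. By the second formula in (\ref{Dg}), the locally Lipschitz function $\log F\circ\gamma$ therefore satisfies
\begin{equation}\label{lip}
\Big|\frac{d}{dt}\log F(\gamma(t))\Big|\le4|\hess r|\quad\text{almost everywhere}.
\end{equation}

To deal with the cut locus we use a variant of Calabi's barrier argument. Fix $t<l$ close to $l$. For $z=\exp_{x_R}v$ near $x_R$, let $z'=\exp_{\gamma(t)}v'$, where $v'$ is the parallel translate of $v$ along $\gamma$. Put
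\[
\tilde r(z)=r(z')+\operatorname{dist}(z',z).
\]
Then $\tilde r$ is smooth and $\tilde r\ge r$, while $\tilde r=l$ and $\nabla\tilde r=\dot\gamma(l)$ at $x_R$. The second variation formula gives $\Delta\tilde r(x_R)\le\Delta r(\gamma(t))-\int_t^l\ric(\dot\gamma,\dot\gamma)$. By (\ref{GRS}) this implies $\Delta_u\tilde r(x_R)\le\xi(t)$. The restriction of $\tilde r$ to the orbit of $x_R$ has a minimum at $x_R$, so also $\D\tilde r\le\xi(t)$.

On the slice, $y+6\log(R-\tilde r)$ has a maximum at $x_R$. Since $\D y>0$, we deduce that $-\xi(t)<1/(R-l)$. Letting $t\to l$ and using (\ref{riccati}), we get
\begin{equation}\label{local}
\lambda(l-t_0)-C_0+\int_{t_0}^l|\hess r|^2\,dt\le\frac1{R-l}.
\end{equation}
If $R-l\ge1$, this bounds $l$. Otherwise put $a=R-l<1$. The choice of $x_R$ gives $F(x_R)\ge2^6F(\gamma(l-a))$. By (\ref{lip}), $\int_{l-a}^l|\hess r|\ge\frac32\log2>1$, and so $\int_{l-a}^l|\hess r|^2>1/a$. Now (\ref{local}) gives $\lambda(l-t_0)\le C_0$.
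\end{proof}

\begin{cor}\label{twosummands}
Let $G/K$ be connected, with $\p=\p_1\oplus\p_2$, where the $\p_i$ are irreducible, inequivalent and not centralised by $\kf$. Then $G/K$ is the principal orbit of an isometric $G$-action on a shrinker if and only if it carries a $G$-invariant Einstein metric.
\end{cor}

\begin{proof}
The Ricci endomorphism of an invariant metric is a scalar $r_i$ on $\p_i$. If there is no invariant Einstein metric, then $r_1-r_2$ has constant sign on the connected space of invariant metrics. So Theorem \ref{nonexistence} applies to one of the summands. Conversely, an invariant Einstein metric has positive constant by Bochner's theorem, since $[\kf,\p]\ne0$. Its product with a Gaussian soliton of any dimension is a shrinker.
\end{proof}

\begin{rmk}
The corollary excludes the space $SU(4)/SU(2)$ of \cite{WZ}. It also excludes the spaces $G/K=SU(\ell+j)/(SO(\ell)U(1)U(j))$ with $\ell\ge32$ and $j=1,2$, which are used in \cite[\S3]{DHW}. In particular, for \emph{any} manifold $B$ there is no $G$-invariant shrinker on $B\times G/K$. In \cite{DHW}, $B$ is the product of a sphere $S^{k+1}$, $k\le\ell/3$, with isotropy irreducible spaces, and the soliton must be invariant under a larger group.
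\end{rmk}

\begin{rmk}
The assumption $[\kf,\m]\neq0$ is needed. The principal orbit $S^1\times S^2$ of $SO(2)\times SO(3)$ on the round $S^4$ satisfies (i), with $\m$ tangent to the circle. In cohomogeneity one we always have $A=0$. Maximising $F$ along a normal geodesic then recovers the theorem of \cite{DHW} in the remaining case $[\kf,\m]=0$, under their assumption (iii). We do not know whether Corollary \ref{twosummands} extends to all $G/K$ with finite fundamental group.
\end{rmk}

\section{\bf A shooting argument for the quaternionic Hopf fibration}

From now on $\lambda=1$, and we put
\[
d=4m,\qquad\ep=1/d,\qquad\Lambda=d+8.
\]
Write the unit round metric of $S^{4m+3}$ as $g_V+g_H$, where $g_V$ is the part along the fibres of $S^{4m+3}\to\HP^m$. We consider the $Sp(m+1)Sp(1)$-invariant metrics
\[
dt^2+f(t)^2g_V+h(t)^2g_H.
\]
Let $L_1=\dot f/f$, $L_2=\dot h/h$ and $\xi=3L_1+dL_2-\dot u$. The Ricci eigenvalues of the orbits are
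\[
r_1=\frac2{f^2}+\kappa,\qquad r_2=\zeta-6\ep\kappa,\qquad\text{where}\quad\zeta=\frac\Lambda{h^2},\quad\kappa=\frac{d\,f^2}{h^4}=\frac{\ep f^2\zeta^2}{(1+8\ep)^2}.
\]
Equation (\ref{GRS}) is equivalent to the system (see \cite[\S\S1, 5]{DHW})
\begin{equation}\label{ode}
\dot L_i+\xi L_i=r_i-1,\qquad\dot\xi=-1-3L_1^2-dL_2^2.
\end{equation}
Define $q$ by $\zeta=e^{-2\ep q}$ and put $v=3L_1-\xi$, so that $L_2=\ep\dot q$ and $\dot u=v+\dot q$. The system becomes
\begin{equation}\label{inner}
\begin{gathered}
\ddot f=-\frac{2(\dot f^2-1)}f+v\dot f+(\kappa-1)f,\qquad\dot v=1+\frac{3\ddot f}f+\ep\dot q^2,\\
\ddot q+\xi\dot q=\frac{\zeta-1}\ep-6\kappa,
\end{gathered}
\end{equation}
which is analytic in $\ep$ at $\ep=0$.

For real $\alpha$ and $b$ there is a solution with $f,v$ odd, $q$ even, and
\[
f=t+\tfrac16bt^3+\cdots,\qquad q(0)=-2\alpha,
\]
which depends analytically on $(\alpha,b,\ep)$. This is a special case of the initial value problem in \cite{Bu}; the dependence on $\ep$ is seen as follows. The vector
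\[
X=\big((f-t)/t^3,\ (\dot f-1)/t^2,\ v/t,\ q,\ \dot q/t\big)
\]
satisfies an analytic system $t\dot X=\mathcal F(t^2,X)$. The map $\mathcal F(0,\cdot)$ vanishes at
\[
X(0)=\big(b/6,\ b/2,\ 1+3b,\ -2\alpha,\ (e^{4\ep\alpha}-1)/(4\ep)\big),
\]
and its derivative there has eigenvalues $0,0,-3,-4,-4$. None of these is a positive integer. By the Briot--Bouquet theorem there is a unique power series solution in $t^2$, and it converges and depends analytically on the parameters.

For $\ep=1/(4m)$ the parity conditions say that we have a smooth soliton near the zero section of the quaternionic line bundle $\HP^{m+1}\setminus\{\mathrm{pt}\}\to\HP^m$. Moreover
\begin{equation}\label{uddot}
\ddot u(0)=1+\alpha+3b+O(\ep).
\end{equation}
For $\ep=b=0$ the solution is
\begin{equation}\label{gauss}
f=v=t,\qquad q=\tfrac12\alpha(t^2-4),\qquad\xi=3/t-t.
\end{equation}

Once $\xi$ is negative, (\ref{ode}) has two strongly unstable directions. We shall use $\alpha$ and $b$ to suppress them, by Wa\.zewski's topological method \cite{Wa}. Put
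\[
\eta=-\xi,\qquad V_i=\eta L_i,\qquad Z_i=\dot L_i=V_i+r_i-1,\qquad\sigma=1+\zeta,\qquad\nu=|1-\zeta|,
\]
and consider the inequalities
\begin{gather}
|Z_1|<\delta\sigma,\qquad|Z_2|<\delta\nu,\label{B}\\
\kappa<2\sigma,\qquad f^{-2}<\sigma/16,\qquad\ep T^2<\nu<\delta\sqrt\ep\,\eta^2,\qquad\eta>t-1.\label{S}
\end{gather}
The constants are chosen in the following order. First $\delta$ is a small absolute constant. Then $T$ is large, then $\beta<1/12$ is small, and finally $\ep$ is small. Let $J$ be one of the intervals $[\frac32,2]$ and $[-2,-\frac32]$, and let $(\alpha,b)$ range over $\Pi=J\times[-\beta,\beta]$.

At $b=0$, in the limit $\ep\to0$, (\ref{gauss}) gives
\begin{equation}\label{gaussZ}
Z_1=-t^{-2},\qquad(1-\zeta)/\ep=\alpha(t^2-4),\qquad Z_2/\ep=\alpha.
\end{equation}
We may therefore assume that all solutions with parameters in $\Pi$ exist on $[0,T]$, have $\dot f>0$ there, and satisfy (\ref{B}) and (\ref{S}) at $t=T$. We may also assume that $1-\zeta(T)$ has the sign of $\alpha$. Let $\tau>T$ be the first time at which (\ref{B}) fails. If (\ref{B}) holds for as long as the solution exists, we put $\tau=\infty$ and call the solution \emph{trapped}.

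\begin{lem}\label{block}
The inequalities (\ref{S}) hold from time $T$ up to and including time $\tau$. If $\tau<\infty$, the solution leaves the region (\ref{B}) transversally.
\end{lem}

\begin{proof}
Write $D=\eta\,d/dt$. In this proof the constants in $O(\cdot)$ are absolute. Suppose that (\ref{B}) and (\ref{S}) hold with weak inequalities. Since $\sigma\le2+\nu$, we have
\[
\sigma\le\delta^3\eta^2,\qquad6\ep\kappa\le12\ep(2+\nu)\le\delta\nu.
\]
Consequently
\begin{equation}\label{V}
V_1=1-r_1+O(\delta\sigma)=O(\sigma),\qquad V_2=(1-\zeta)(1+O(\delta)),
\end{equation}
and
\[
\dot\eta=1+\frac{3V_1^2}{\eta^2}+\frac{V_2^2}{\ep\eta^2}=O(\delta^2\eta^2).
\]
We also have $D\log\zeta=-2V_2$, $D\log f=V_1$ and $D\log\kappa=2V_1-4V_2$. In particular
\begin{equation}\label{nu}
D\log\nu=2\zeta(1+O(\delta))>0.
\end{equation}
This preserves $\nu>\ep T^2$, and $\dot\eta\ge1$ preserves $\eta>t-1$.

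We check the other three inequalities in (\ref{S}). If $\kappa=2\sigma$, then
\[
D\log(\kappa/\sigma)=-2r_1+2\sigma-4/\sigma+O(\delta\sigma)\le-2\sigma+O(\delta\sigma)<0.
\]
If $f^{-2}=\sigma/16$, then $\kappa\le16\ep\sigma$, and
\[
D\log(f^{-2}/\sigma)=2r_1-2(1+\zeta^2)/\sigma+O(\delta\sigma)\le\sigma/4-\sigma+O(\delta\sigma)<0.
\]
If $\nu=\delta\sqrt\ep\,\eta^2$, then
\[
D\log(\nu/\eta^2)=D\log\nu-2\dot\eta\le3\sigma-\delta^2\eta^2<0.
\]
So (\ref{S}) persists.

Finally $DZ_i=\eta^2Z_i+\dot\eta V_i+Dr_i$, where $Dr_1=O(\sigma^2)$ and $Dr_2=O(\sigma\nu)$. Hence
\[
D(Z_1/\sigma)=\eta^2\big(Z_1/\sigma+O(\delta^2)\big),\qquad D(Z_2/\nu)=\eta^2\big(Z_2/\nu+O(\delta^2)\big),
\]
which proves transversality.
\end{proof}

To decide where a solution leaves (\ref{B}) we use the function $\E=u+\text{const}$ of \cite[\S1]{DHW}, normalised so that
\[
\ddot\E+\xi\dot\E+2\E=0.
\]
Thus $\E(0)=-2\ddot u(0)$. Let $w=f^3\exp(-\int_0^tv)$, so that $\dot w=\xi w$, and form the Wronskian
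\[
\Omega=\ep^{-1}w\,(\E\dot q-\dot\E q).
\]
By (\ref{inner}),
\begin{equation}\label{wronskian}
\Omega(t)=\int_0^tw\,\E\;\frac{e^{-2\ep q}-1+2\ep q-6\ep\kappa}{\ep^2}\;dt.
\end{equation}
At $\ep=0$ the fraction equals $2q^2-6f^2$. On the solution (\ref{gauss}) we have $w=t^3e^{-t^2/2}$ and $\E=\frac12(1+\alpha)(t^2-4)$. The integrals $\int_0^\infty(t^2-4)^kw\,dt$ are $0$, $16$, $64$ for $k=1,2,3$. The limiting value of (\ref{wronskian}), taken over $[0,\infty)$, is therefore
\[
I(\alpha)=16(1+\alpha)(\alpha^2-3).
\]
The root $\alpha=-1$ comes from the symmetric metric on $\HP^{m+1}$. The other two roots will give new solitons. For either choice of $J$, the function $I$ is negative at the left endpoint and positive at the right endpoint.

\begin{lem}\label{signs}
Let $\ep_j\to0$ and $(\alpha_j,b_j)\to(\alpha,b)$ in $\Pi$, and let $\tau_j$ be the corresponding exit times. The following hold for large $j$.
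\begin{enumerate}
\item[a.] If $b\ne0$, then $\tau_j<\infty$ and $\ddot f(\tau_j)$ has the sign of $b$.
\item[b.] If $b=0$ and $\alpha^2\neq3$, then $\tau_j<\infty$. If in addition $|Z_2|=\delta\nu$ at $\tau_j$, then $Z_2(\tau_j)$ has the sign of $I(\alpha)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $s_j=\min(\tau_j,\log(1/\ep_j))$. We first estimate the solutions on $[T,s_j]$. We drop the index $j$, and constants may now depend on $\delta$ and $T$ but not on $j$.

While $\zeta<1.1$, (\ref{nu}) gives $\dot\nu/\nu\le3/t$. Hence $\nu=O(\ep t^3)$, and in particular $\zeta<1.1$ throughout. By (\ref{B}), $V_1\le3/2$, so $f=O(t^2)$ and $\kappa=O(\ep t^4)$. Then (\ref{B}) and (\ref{S}) give $V_1\ge1/2$. Next $\dot\eta=1+O(t^{-2})+O(\ep t^4)$, and so
\begin{equation}\label{innerest}
\begin{gathered}
\eta=t+O(1),\qquad v=t+O(1),\qquad w=O\big(e^{-(t-1)^2/2}\big),\\
q=O(t^3),\qquad\dot q=O(t^2).
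\end{gathered}
\end{equation}
These bounds show that the solution does exist up to time $s_j$. Passing to a subsequence, assume that $s_j\to s_\infty\le\infty$. The solutions converge, uniformly on bounded parts of $[0,s_j]$, to the solution of (\ref{inner}) with $\ep=0$ and parameters $(\alpha,b)$.

a. The limit solution has $\dot f>0$ up to time $s_\infty$, and differentiating (\ref{inner}) gives
\[
\dddot f=(v-L_1)\ddot f+2\dot f(\dot f^2-1)/f^2.
\]
(Compare the analysis of rotationally symmetric shrinkers in \cite{Kot}.) For small $t>0$ both $\ddot f$ and $\dot f-1$ have the sign of $b$, and this equation shows that they keep it. For $t\geq T$ we have $v-L_1=\eta+2L_1\ge t-1$, so $|\ddot f|\ge ce^{(t-1)^2/2}$ with $c>0$. On the other hand $|\ddot f|=f|Z_1+L_1^2|=O(t^2)$. Thus $s_\infty<\infty$. It follows that $s_j=\tau_j$ for large $j$, and that $\ddot f(\tau_j)$ has the sign of $b$.

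b. The limit is (\ref{gauss}). By (\ref{gaussZ}), the limits of $|Z_1|/\sigma$ and $|Z_2|/\nu$ are less than $\delta$ for all $t\ge T$. Hence $s_\infty=\infty$. By (\ref{innerest}) the integrand in (\ref{wronskian}) is $O(t^9e^{-(t-1)^2/2})$, so dominated convergence gives
\[
\Omega(s_j)\to I(\alpha)\ne0.
\]
Put $\E_0=\E-q$. Then $\dot\E_0=v$, so $\E_0=t^2/2+O(t)$, and $\Omega=\ep^{-1}w(\E_0\dot q-vq)$. At $t=s_j$ we have
\[
\ep\dot q=\frac{1-\zeta+Z_2+6\ep\kappa}{\eta},\qquad\ep q=\frac{1-\zeta}2\,(1+o(1)),\qquad\ep\kappa=o(\nu),
\]
where the last estimate uses $\nu>\ep T^2$. Therefore
\[
\Omega(s_j)=\frac{w\,s_j}{2\ep^2}\,\big(Z_2+o(\nu)\big).
\]
If $s_j=\log(1/\ep_j)$ along a subsequence, the right side tends to zero by (\ref{innerest}), which is impossible. So $s_j=\tau_j$ for large $j$, and the same formula gives the sign of $Z_2$.
\end{proof}

\begin{prop}\label{trapped}
For either choice of $J$ and all large $m$, there is a trapped solution with parameters in $\Pi$. As $m\to\infty$, the parameters of any such solutions satisfy $b\to0$ and $\alpha^2\to3$.
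\end{prop}

\begin{proof}
The second assertion follows from Lemma \ref{signs}. For the first, suppose that $\ep$ is small and that no solution is trapped. By Lemma \ref{block} the map
\[
\Psi=(\Psi_1,\Psi_2)=\big(\ddot f(\tau),Z_2(\tau)\big)
\]
is continuous on $\Pi$. Where $\Psi_1=0$ we have $|Z_1|=L_1^2=O(\delta^3\sigma)<\delta\sigma$ at time $\tau$, and so $|Z_2|=\delta\nu$. In particular $\Psi$ has no zeros.

Let $\alpha_0$ be the midpoint of $J$. For small $\ep$ the following two statements hold.
\begin{itemize}
\item On the sides $b=\pm\beta$, the function $\Psi_1$ has the sign of $b$.
\item On the sides $\alpha\in\partial J$, the function $\Psi_2$ has the sign of $\alpha-\alpha_0$ wherever $\Psi_1=0$.
\end{itemize}
Indeed, a sequence of counterexamples to the first contradicts Lemma \ref{signs}a. A sequence of counterexamples to the second has $b_j\to0$ by Lemma \ref{signs}a, and then contradicts Lemma \ref{signs}b.

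By compactness, for large $C$ the function $\tilde\Psi_2=\Psi_2+C(\alpha-\alpha_0)|\Psi_1|$ has the sign of $\alpha-\alpha_0$ on the whole of the sides $\alpha\in\partial J$. Each component of $(\Psi_1,\tilde\Psi_2)$ thus takes opposite signs on its own pair of opposite sides of $\Pi$. By the Poincar\'e--Miranda theorem this map has a zero. That is a zero of $\Psi$, a contradiction.
\end{proof}

\section{\bf Non-K\"ahler shrinkers}

We now fix a large $m$ and find the geometry of the trapped solutions. It depends on the sign of $\alpha$.

\begin{prop}\label{conical}
A trapped solution with $\alpha>0$ exists for all $t\geq0$. The ratios $f/t$ and $h/t$ tend to positive limits, and the curvature is $O(t^{-2})$.
\end{prop}

\begin{proof}
Here $\zeta<1$, so $r_i$, $V_i$ and $Z_i$ are bounded for $t\ge T$. With constants depending on $m$, we have $\dot\eta=1+O(\eta^{-2})$. Thus the solution exists for all time and $\eta=t+O(1)$.

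By (\ref{V}) and (\ref{nu}), $D\log\zeta\le-\nu(T)$, so $\zeta$ decays like a power of $t$. Then eventually $D\log\kappa=2V_1-4V_2\le-1$, so $\kappa$ also decays like a power. By (\ref{B}) and (\ref{S}) we then have $V_1\ge1/2$ eventually, and the same decay holds for $f^{-2}$. Hence $r_i=O(t^{-c})$ for some $c\in(0,1)$.

Next, $\dot Z_i=\eta Z_i+O(1/t)$. Since $Z_i$ is bounded, integrating from infinity gives $Z_i=O(t^{-2})$. Therefore
\[
L_i=\frac{1-r_i+Z_i}\eta=\frac1t+O(t^{-1-c}),
\]
and $f/t$ and $h/t$ have positive limits. As $L_i=O(t^{-1})$ and $\dot L_i=O(t^{-2})$, the Gauss, Codazzi and Riccati equations give the curvature bound.
\end{proof}

\begin{prop}\label{closing}
A trapped solution with $\alpha<0$ closes up smoothly at a point, at finite distance from the singular orbit.
\end{prop}

\begin{proof}
Here $\zeta>1$. Define a new time $\theta$ by $d\theta=\zeta\,dt/\eta$, and denote $d/d\theta$ by a prime. By (\ref{nu}), $(\log\nu)'=2+O(\delta)$. On a bounded range of $\theta$, the function $\zeta$ is therefore bounded. So are $f^{\pm1}$, $V_i$ and $\dot\eta$, and then also $\eta$ and $t$, because $(\log\eta)'=\dot\eta/\zeta$. Hence the solution exists for all large $\theta$, and $\zeta\to\infty$.

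Introduce the variables
\[
z=1/\zeta,\qquad\rho=\kappa/\zeta,\qquad Y=\zeta/(\ep\eta^2),\qquad U_i=V_i/\zeta.
\]
They satisfy the analytic system
\begin{equation}\label{outer}
\begin{gathered}
z'=2zU_2,\qquad\rho'=2\rho(U_1-U_2),\qquad Y'=-2Y(U_2+\Phi),\\
U_i'=\frac{U_i+R_i-z}{\ep Y}+U_i(2U_2+\Phi),
\end{gathered}
\end{equation}
where
\[
\Phi=z+Y(3\ep U_1^2+U_2^2),\qquad R_1=\rho+\frac{2d}{\Lambda^2\rho},\qquad R_2=1-6\ep\rho.
\]
The origin of Euclidean space corresponds to the critical point $p_*$ given by
\[
z=0,\qquad\rho_*=\frac d\Lambda,\qquad Y_*=\frac{d\Lambda}{(d+3)^2},\qquad U_1=U_2=U_*=-\frac{d+3}\Lambda.
\]

\emph{Step 1: the solution converges to $p_*$.} The constants in $O(\cdot)$ are again absolute. By (\ref{B}) and (\ref{S}), we have $U_i+R_i-z=O(\delta)$, $\rho\le4$, and $R_1-\rho=2/(f^2\zeta)\le1/4$. Also $R_1-\rho\le2\ep/\rho$. For large $\theta$,
\[
(\log\rho)'=2\big(1-R_1+O(\delta)\big),\qquad(\log Y)'=2\big(1-Y+O(\delta)(1+Y)\big).
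\]
The first equation shows that eventually $\rho\ge1/2$, and then that $\rho=1+O(\delta)$. The second gives $Y=1+O(\delta)$. So the solution eventually stays within $O(\delta)$ of $p_*$.

In this neighbourhood use the coordinates
\[
X=(z,\ \rho-\rho_*,\ Y-Y_*),\qquad W_i=U_i+R_i-z+1/\Lambda,
\]
which vanish at $p_*$. At $\ep=0$ and $W=0$ the first three equations of (\ref{outer}) read
\[
z'=-2z(1-z),\qquad\rho'=2\rho(1-\rho),\qquad Y'=-2Y\big(2z-1+Y(1-z)^2\big).
\]
Their linearisation at $(0,1,1)$ is $-2$ times the identity. Since $1/(\ep\Lambda)=1/(1+8\ep)$ is smooth in $\ep$, it follows that
\begin{equation}\label{slowfast}
X'=-2X+O(|W|+\delta|X|),\qquad W'=\frac W{\ep Y}+O(|X|+|W|).
\end{equation}
If $|W|>\delta|X|$ at some late time, then for small $\ep$ this inequality persists and $|W|'\ge|W|/(4\ep)$. That is impossible, as $W$ is bounded. Hence $|W|\le\delta|X|$, so $|X|'\le-|X|$, and the solution tends to $p_*$.

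\emph{Step 2: the stable manifold of $p_*$.} By (\ref{slowfast}) and Gershgorin's theorem, the linearisation at $p_*$ has two eigenvalues with large positive real part. To find the other three we use three explicit shrinkers, written in terms of the distance $s=-t$ from a point:
\begin{itemize}
\item the Gaussian soliton, $f=h=s$, $u=s^2/2$;
\item the round sphere, $f=h=a\sin(s/a)$ with $a^2=d+3$;
\item the symmetric space $\HP^{m+1}$, $h=a\sin(s/a)$, $f=h\cos(s/a)$ with $a^2=d+12$.
\end{itemize}
Each gives an invariant curve of (\ref{outer}) through $p_*$, parametrised analytically by $z=h^2/\Lambda$. Since $z'=2zU_2$, the three tangent vectors are eigenvectors with eigenvalue $2U_*$.

These vectors are linearly independent. Indeed, $\rho=df^2/(\Lambda h^2)$ has nonzero $z$-derivative only on the third curve. Also $Y=d\Lambda/(\eta h)^2$, where $\eta h=d+3-h^2$ on the first curve and $\eta h=d+3-h^2/2+O(h^4)$ on the second.

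Thus $p_*$ is hyperbolic, and on its three-dimensional analytic stable manifold the vector field has linear part $2U_*\,\mathrm{Id}$. Such a field has no resonances, so it is analytically linearisable by Poincar\'e's theorem \cite[Ch.~5]{Ar}. Along our solution all five variables are therefore analytic functions of $e^{2U_*\theta}$ near $0$. The equation for $z$ shows that $ze^{-2U_*\theta}$ has a positive limit. Hence the variables are analytic functions of $z$, or equivalently of $h^2$.

\emph{Step 3: smoothness.} We have
\[
\dot h=U_2\sqrt{\ep\Lambda Y},\qquad\frac{f^2}{h^2}=\ep\Lambda\rho,\qquad h\dot u=\sqrt{d\Lambda/Y}\,\big(1+Y(3\ep U_1+U_2)\big).
\]
These are analytic functions of $h^2$, with values $-1$, $1$ and $0$ at $p_*$. So $h$ vanishes at a finite time $t_1$. With $s=t_1-t$, the functions $h^2/s^2$, $f^2/s^2$ and $u$ are analytic in $s^2$, and the first two equal $1$ at $s=0$. On a ball in $\R^{4m+4}$ the metric is
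\[
\frac{h^2}{s^2}\,g_{\rm eucl}+\frac{1-h^2/s^2}{s^2}\,(s\,ds)^2+\frac{f^2-h^2}{s^4}\,(s^4g_V).
\]
The tensors $s\,ds$ and $s^4g_V$ have polynomial coefficients, so the metric is analytic at the origin.
\end{proof}

\begin{thm}\label{existence}
There is an $m_0$ such that, for every $m\ge m_0$, each of the manifolds $\HP^{m+1}$ and $\HP^{m+1}\setminus\{\mathrm{pt}\}$ carries a complete $Sp(m+1)Sp(1)$-invariant shrinking gradient Ricci soliton which is not Einstein, is locally irreducible, and is nowhere locally K\"ahler. The noncompact soliton is asymptotically conical, with quadratic curvature decay. As $m\to\infty$, the value $\ddot u(0)$ tends to $1-\sqrt3$ in the compact case and to $1+\sqrt3$ in the noncompact case.
\end{thm}

\begin{proof}
Propositions \ref{trapped}, \ref{conical} and \ref{closing} give the solitons, and (\ref{uddot}) gives the limits of $\ddot u(0)$. Along the singular orbit $\HP^m$, the Hessian of $u$ vanishes in tangential directions and equals $\ddot u(0)\neq0$ in normal directions. So the metrics are not Einstein.

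The metrics are real analytic and the manifolds are simply connected. Hence local and global holonomy agree. By de Rham's theorem it is enough to exclude a global K\"ahler structure and a global Riemannian product.

If the metric were K\"ahler, then $\hess u=g-\ric$ would commute with the complex structure. Its kernel $T\HP^m$ along the singular orbit would be complex, so $\HP^m$ would be a compact K\"ahler manifold. This is impossible, since $b_2(\HP^m)=0$.

The manifold $\HP^{m+1}$ is not a product, because its rational cohomology ring has a single generator. Suppose that the noncompact example were a product $M_1\times M_2$ of positive-dimensional factors, with $M_1$ noncompact. Since the curvature tends to zero at infinity, $M_2$ would be flat, hence Euclidean. Then $M_1$ would be flat for the same reason, and the manifold would be contractible. But it retracts onto $\HP^m$.
\end{proof}

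\begin{rmk}
The compact examples lie outside the searches of \cite[\S5]{DHW}, where for these principal orbits the $S^3$ fibre is required to collapse at both ends. Our argument says nothing about small $m$, and we have not proved uniqueness of either soliton.
\end{rmk}

\end{document}
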